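\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage{mathtools,amsthm,amssymb,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Alt}{Alt}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\Soc}{Soc}
\DeclareMathOperator{\Ann}{Ann}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\qp}{qp}
\DeclareMathOperator{\poly}{poly}
\newcommand{\F}{\mathbb{F}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\bT}{\mathbf{T}}
\newcommand{\bU}{\mathbf{U}}
\newcommand{\bC}{\mathbf{C}}
\newcommand{\step}[1]{\medskip\noindent\textbf{#1}\par\medskip}

\title{Quasipolynomial-time reduction of permutation group isomorphism to $p$-groups of class two}
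\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Isomorphism of finite groups given by Cayley tables was recently shown to be decidable in polynomial time,
but much less is known for groups given by generators. It has long been believed that $p$-groups of class two
are the hardest case of the problem. We prove this for permutation groups and their quotients:
computing the coset of isomorphisms between two such groups is equivalent, under randomized quasipolynomial-time reductions,
to the same problem for $p$-groups of class two, and also to the same problem for $3$-tensors over prime fields.
The reduction applies to matrix $p$-groups of any class and exponent as well; an earlier reduction of Grochow and Qiao
requires exponent $p$ and class less than~$p$. The main new tool says that $1$-cocycles on irreducible modules
of groups of Lie type in defining characteristic are polynomials of polylogarithmic degree.
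\end{abstract}

\section{Introduction}

A finite group can be given to an isomorphism test by its Cayley table or by generators.
For Cayley tables the starting point is the generator enumeration algorithm~\cite{miller}.
Polynomial-time tests for various extensions of abelian groups were found by Grochow and Qiao~\cite{gq17}
and by Skresanov~\cite{skr}, and Sun~\cite{sun} obtained an $|G|^{o(\log |G|)}$ bound for $p$-groups of class two and exponent~$p$.
Recently Qiao and Zhang gave a polynomial-time test for all groups, see the account in~\cite{zwz}.
A subgroup of $\Sym(n)$ given by generators can have order exponential in $n$, so these results
leave open the complexity of the problem in the form in which it arises in computational group theory.

For decades, $p$-groups of class two have been regarded as the hardest case.
They are closely related to \emph{tensor isomorphism}, where one is given two elements of $\F_p^a\otimes\F_p^b\otimes\F_p^c$
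and looks for the elements of $\GL_a(p)\times\GL_b(p)\times\GL_c(p)$ mapping one to the other.
The first formal support for this belief is due to Grochow and Qiao~\cite[Section~3.3]{gq19}, who reduced
isomorphism of matrix $p$-groups of exponent $p$ and class less than $p$ to tensor isomorphism, and from there to groups of class two.
Their proof uses the Lazard correspondence, so it does not apply to nonabelian $2$-groups or to groups which are not nilpotent.
Groups of class two and larger odd exponent were related to tensors over rings in~\cite{gqss}.

We give a reduction with no assumption on the structure of the groups. Throughout the paper, to solve an isomorphism problem
means to compute the \emph{coset of isomorphisms}, that is, to find one isomorphism and generators of the automorphism group,
or to report that there is no isomorphism. Isomorphisms of permutation groups are abstract isomorphisms, and all logarithms are base~$2$.

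\begin{theorem}\label{main}
Let $G$ and $G_0$ be subgroups of $\Sym(n)$, or quotients of such subgroups, given by generators.
Given an oracle for tensor isomorphism over the fields $\F_p$, $p\le n$, we can compute the coset of isomorphisms
from $G$ to $G_0$ by a Monte Carlo algorithm in time $\exp((\log n)^{O(1)})$.
The same holds for $p$-subgroups of $\GL_d(p)$ given by generating matrices, with $n=d+p$.
\end{theorem}

The usual construction of a $p$-group from a tensor produces a matrix group, which need not have a faithful
permutation representation of small degree. A modification gives the converse of Theorem~\ref{main}.

\begin{theorem}\label{hard}
Given two $3$-tensors over $\F_p$, we can construct two permutation $p$-groups of class two and exponent $p$
(exponent $4$ if $p=2$) which are isomorphic if and only if the tensors are. The coset of isomorphisms of the tensors
can be recovered from that of the groups. Both algorithms are deterministic and work in time polynomial in $p$ and the dimensions.
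\end{theorem}

\begin{corollary}
The isomorphism problems for the following objects are equivalent under randomized quasipolynomial-time Turing reductions:
\begin{enumerate}
\item arbitrary quotients of permutation groups;
\item permutation $p$-groups of class two and exponent $p$ (exponent $4$ if $p=2$);
\item $3$-tensors over prime fields $\F_p$, with $p$ written in unary.
\end{enumerate}
In particular, a quasipolynomial algorithm for one of them gives a randomized quasipolynomial algorithm for all three.
\end{corollary}

We do not know whether the reduction in Theorem~\ref{main} can be made polynomial, or whether an oracle
which only decides isomorphism of tensors would suffice.

As in the algorithm of Cannon and Holt~\cite{ch}, and as in~\cite{gq17,skr}, we lift isomorphisms through the layers
of a normal series by comparing actions and cohomology classes. This leads to orbit problems for a linear group $\Gamma$
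which is known only by generators, while the oracle can search only in stabilizers of tensors.
Going down a composition series of the module, as Luks does for solvable groups~\cite{luks}, we arrive at an affine action of $\Gamma$
with irreducible linear part. The difficult case is that of a large group of Lie type acting without a fixed point.
The next result, which may be of independent interest, lets us describe the points of such an affine space by tensors of quasipolynomial size.

\begin{theorem}\label{cocycle}
Let $H\le\GL_d(p)$ be an irreducible group with a subnormal simple subgroup of Lie type in characteristic~$p$.
Then the coordinates of every $1$-cocycle $c:H\to\F_p^d$ are polynomials of degree $O((\log d)^C)$
in the matrix entries of $h$ and $h^{-1}$, $h\in H$. The constants are absolute.
\end{theorem}

Theorem~\ref{cocycle} is related to the comparison of finite and rational cohomology by Cline, Parshall, Scott and van der Kallen~\cite{cpsk}.
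That comparison needs a large field, whereas our bound is uniform in the field and the rank, and covers cocycles
which do not extend to the algebraic group. The proof of Theorem~\ref{main} also uses Babai's algorithm~\cite{babai}
and the classification of finite simple groups. It does not use the result of Qiao and Zhang.

Section~\ref{sprem} contains preliminaries. We prove Theorem~\ref{cocycle} in Section~\ref{scoc},
and in Section~\ref{sorb} we find short orbits for the linear groups which it does not cover.
Section~\ref{strans} combines these tools into an algorithm for orbit problems.
Theorems~\ref{main} and~\ref{hard} are proved in Sections~\ref{smain} and~\ref{shard}.

\section{Preliminaries}\label{sprem}

For $N\ge2$ we write $\qp(N)$ for any quantity bounded by $\exp(C(\log N)^C)$ with an absolute constant $C$.
Note that $\qp(\qp(N))=\qp(N)$; we nest such bounds only a bounded number of times.
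Groups act on the left, and $\Bbbk$ is the algebraic closure of $\F_p$.
A coset is either empty or given by a representative and generators of a subgroup.
Randomized subroutines are run with error probability small enough for a union bound over all calls.

For quotients of permutation groups one can test membership, express elements through the generators,
and find presentations, kernels of actions, socles and their simple factors in polynomial time~\cite{kl,seress}.
Alternating groups can be recognized constructively~\cite[Section~10.2]{seress}.
Homomorphisms are given by images of generators. Composition series, socles and isomorphisms of modules
over finite fields of characteristic $p$ can be found in time polynomial in $p$ and the input length~\cite{ronyai}.

\begin{proposition}[\cite{babai}]\label{string}
Suppose that a finite group, whose elements are encoded by strings of length at most $N$, acts on a set of size at most $N$.
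Given a coset in the group and two subsets, we can find the subcoset mapping the first subset to the second
with $\qp(N)$ operations.
\end{proposition}

Babai's algorithm treats the permutation image. To return to the group, we lift generators and add the kernel,
which is the normal closure of the lifted relators of the image. Normal closures, and generating sets of size $O(N)$,
are found by the Monte Carlo algorithms of~\cite[Chapter~2]{seress}.

\begin{proposition}[\cite{bb}]\label{beals}
Let $H\le\GL_d(p)$, where $d,p\le N$, and suppose that all composition factors of $H$ embed in $\Sym(N)$.
Then constructive membership in $H$, a presentation and a composition series can be computed in Las Vegas time polynomial in $N$ and the input length.
\end{proposition}

For such groups we therefore get kernels of homomorphisms, a chief series and the socle in time $\qp(N)$.
Indeed, the Fitting subgroup is the centralizer of all chief factors, its center is the kernel of its action on its linear span,
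and the abelian minimal normal subgroups are found in this center by module algorithms. A nonabelian minimal normal subgroup
is the last derived subgroup of the centralizer of all other factors of the chief series.

We need the following consequences of the classification of finite simple groups. As usual, $F^*(P)$ is the generalized Fitting subgroup of $P$.

\begin{proposition}\label{cfsg}
\begin{enumerate}
\item A simple section of $\Sym(N)$ embeds in $\Sym(N)$, and it is alternating or has order $\qp(N)$.
A nonabelian simple subgroup of $\GL_N(p)$ is alternating of degree $O(N)$, or is of Lie type in characteristic $p$, or has order $\qp(N)$.
\item If $P$ is a primitive permutation group of degree at most $N$, then $\Soc(P)$ is a product of at most $\log N$
isomorphic simple groups, and both $|P:\Soc(P)|$ and $|\Out(P)|$ are $\qp(N)$.
\item If $P\le\GL_d(p)$ is irreducible and primitive, and $d,p\le N$, then $|P:F^*(P)|=\qp(N)$.
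\end{enumerate}
\end{proposition}

For the first part see~\cite{cameron,ls}. The second follows from the O'Nan--Scott theorem~\cite{dm}:
an affine group has order at most $N^{1+\log N}$, and otherwise $\Aut(P)$ embeds in $\Aut(\Soc(P))$,
while $|\Out(S)|=O(\log|S|)$ for nonabelian simple $S$. In the third part, $P$ has at most $\log d$ components.
Up to index at most $d$, the group $P/F^*(P)$ is controlled by their outer automorphisms and permutations,
and by symplectic groups on spaces whose orders have product at most $d^2$, see~\cite[Section~2]{lmm}.

A \emph{system} over $\F_p$ is a list of vector spaces with a list of tensors, each lying in a tensor product
of one, two or three of these spaces and their duals. An isomorphism between two systems on the same spaces is a tuple of
invertible linear maps which takes the first list of tensors to the second. Futorny, Grochow and Sergeichuk~\cite{fgs}
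reduced isomorphism of systems to that of $3$-tensors. Since we need the whole coset, we give a proof.

\begin{proposition}\label{systems}
The coset of isomorphisms between two systems over $\F_p$ can be found in polynomial time with one call to the oracle.
\end{proposition}
\begin{proof}
First, the oracle finds isomorphisms of unitary associative algebras, by an argument of Albert~\cite{albert}.
An isomorphism of their multiplication tensors is a triple of linear bijections with $\gamma(xy)=\alpha(x)\beta(y)$.
Then $\alpha(1)$ and $\beta(1)$ are units, and $x\mapsto\alpha(1)^{-1}\alpha(x)$ is an algebra isomorphism.
This assignment respects composition and gives all algebra isomorphisms.

Next, given two lists of subspaces $R_j,R_j'\le V^{\otimes3}$, $j=1,\dots,m$, we find all $g\in\GL(V)$ with $gR_j=R'_j$ for all $j$.
Let $B$ be the tensor algebra of $V$ truncated above degree three, so that each $R_j$ is an ideal of $B$. Set
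\[
A=\begin{pmatrix}B&\bigoplus_j (B/R_j)\otimes\F_p^{j+1}\\[2pt]0&\prod_j M_{j+1}(\F_p)\end{pmatrix},
\]
and define $A'$ from the second list. Let $J$ be the radical, and let $e_0,\dots,e_m$ be the identities of $B$ and of the matrix algebras.
The simple factors of $A/J$ have distinct dimensions, so an isomorphism $A\to A'$ induces a linear map $g$ on $e_0(J/J^2)e_0=V$.
After conjugation by an element of $1+J$, which does not change $g$, the isomorphism preserves all $e_j$.
The annihilator of $e_0Ae_j$ in $B$ is $R_j$, hence $gR_j=R'_j$. Conversely, every such $g$ extends to an isomorphism.

Finally, for a system on spaces $V_j$ put $V=\F_pv_0\oplus\bigoplus_j(V_j\oplus V_j^*)$.
List the tensor cubes of all these summands. For each tensor $y$ of the system, and for each identity tensor $y\in V_j\otimes V_j^*$,
pad $y$ with factors $v_0$ to order three and list the line through $y+v_0^{\otimes3}$.
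The maps taking one such list to the other, scaled so as to fix $v_0$, are exactly the isomorphisms of the systems.
\end{proof}

We can adjoin to a system a dual, a direct sum, a tensor product, a subspace or a quotient of its spaces,
with the structure maps as new tensors. The action on the new space is then the induced one,
and the only new condition is that the subspaces involved are preserved.

\section{Polynomial cocycles}\label{scoc}

Let $H$ be a finite group and $L$ a finite-dimensional $\Bbbk H$-module.
A \emph{cocycle} is a map $c:H\to L$ with $c(gh)=c(g)+gc(h)$.
A \emph{twist} of a $\Bbbk$-valued function $a$ is $a^{p^i}$, $i\in\mathbb{Z}$.
Let $R_t$ be the span of all products of at most $t$ twists of the functions $a(h)$ and $a(h^{-1})$, where $a$ is a matrix coefficient of $L$.
This space is closed under left and right translations, inversion and twists.
A vector-valued function has \emph{degree} at most $t$ if its coordinates lie in $R_t$.
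When the matrices of $H$ have entries in $\F_p$, twists give nothing new, so this is the degree in Theorem~\ref{cocycle}.

\begin{lemma}\label{normal}
Suppose that $K\unlhd H$ fixes no nonzero vector of $L$. If a cocycle $c$ has degree at most $t$ on $K$, then it has degree at most $2t+2$ on $H$.
\end{lemma}
\begin{proof}
For $s\in K$ we have $(1-s)h^{-1}c(h)=h^{-1}c(hsh^{-1})-c(s)$, and the right side has degree at most $2t+1$ in $h$.
The linear map $x\mapsto((1-s)x)_{s\in K}$ is injective, so $h^{-1}c(h)$ has degree at most $2t+1$.
\end{proof}

\begin{lemma}\label{local}
Let $L$ be irreducible, $c$ a cocycle, $f\ne0$ a linear form on $L$, and $\varphi=f\circ c$.
If $\delta\in R_t$, $\delta\varphi\in R_t$ and $\delta(1)\ne0$, then $c$ has degree at most $2t+1$.
\end{lemma}
\begin{proof}
Choose a basis $x\mapsto\delta(xy_i)$ of the span of the right translates of $\delta$, and write $\delta(xy)=\sum_i\delta(xy_i)a_i(y)$.
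The $a_i$ are linear combinations of left translates of $\delta$, so $a_i\in R_t$.
Since $\varphi(x)=\varphi(xy_i)-f(xc(y_i))$, the functions $\delta(xy_i)\varphi(x)$ lie in $R_{t+1}$. Hence
\[ \delta(1)\varphi(x)=\sum_i\delta(xy_i)\varphi(x)\,a_i(x^{-1}) \]
lies in $R_{2t+1}$. So does $f(yc(x))=\varphi(yx)-\varphi(y)$ for every $y\in H$, and the forms $f\circ y$ span $L^*$.
\end{proof}

\begin{lemma}\label{unip}
Suppose that $H$ is faithful on $L$ and acts trivially on the factors of a flag of length $\ell$ in $L$.
Then every cocycle $c:H\to L$ has degree at most~$\ell^2$.
\end{lemma}
\begin{proof}
Let $J$ be the algebra of maps sending each term of the flag into the next one, and set $H_i=H\cap(1+J^i)$.
Then $J^\ell=0$ and $H_i/H_{i+1}$ embeds in the additive group $J^i/J^{i+1}$.
Choose $g_1,\dots,g_r\in H$ with depths $d_1\le\dots\le d_r$ so that the elements of depth $i$ give a basis of $H_i/H_{i+1}$ over $\F_p$.
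Each $h\in H$ is uniquely $g_1^{a_1}\cdots g_r^{a_r}$ with $0\le a_j<p$. Putting $y_j=g_j-1$, we have in the group algebra
\begin{equation}\label{expand}
h=\sum_{0\le s_j<p}\binom{a_1}{s_1}\cdots\binom{a_r}{s_r}\,y_1^{s_1}\cdots y_r^{s_r}.
\end{equation}
We show by induction that $a_j\in R_{d_j}$. Modulo $J^{i+1}$, equation~\eqref{expand} expresses $\sum_{d_j=i}a_jy_j$
through $h$ and the terms with $\sum s_jd_j\le i$ which involve only smaller depths. So this sum has degree at most $i$ modulo $J^{i+1}$.
Its $y_j$ are $\F_p$-independent modulo $J^{i+1}$, hence each of its $a_j$ is a linear combination of twists of its coordinates.
This proves the claim.

The linear extension of $c$ vanishes on the $(\ell+1)$-st power of the augmentation ideal.
Applying it to~\eqref{expand}, we write $c(h)$ as a polynomial of degree at most $\ell$ in the $a_j$.
\end{proof}

\noindent\emph{Proof of Theorem~\ref{cocycle}.}
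Put $m=\log d$. All bounds $\poly(m)$ below are absolute.

\step{Step 1. Reduction and notation.}
The normal closure $K$ of the simple subgroup $S$ is a direct product of its conjugates.
By Clifford's theorem, $\Bbbk^d$ is a direct sum of nontrivial irreducible $K$-modules, and on each of them some conjugate of $S$
acts completely reducibly with no nonzero fixed vectors. Applying Lemma~\ref{normal} twice, we see that it suffices to treat
a cocycle $c:S\to L$, where $L$ is a nontrivial irreducible $\Bbbk S$-module of dimension at most $d$.

Groups of bounded order are covered by interpolation. So let $S$ be the central quotient of $\bG^\sigma$,
where $\bG$ is a simply connected simple algebraic group of rank $r\le d$ and $\sigma$ is a Steinberg endomorphism.
We regard $c$ as a cocycle on $\bG^\sigma$. See~\cite{mt} for the standard facts used below.
Fix a $\sigma$-stable maximal torus $\bT$ in a $\sigma$-stable Borel subgroup. Since $\bT^\sigma$ is a $p'$-group,
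after subtracting a coboundary we may assume that $c$ vanishes on it.

By Steinberg's theorems, $L$ extends to an irreducible $\bG$-module. Each of the $\bG$-modules $L$, $L\circ\sigma$, $L\circ\sigma^2$
is a tensor product of at most $m$ Frobenius twists of nontrivial restricted irreducible modules.
Let $V_1,\dots,V_s$, $s\le3m$, be all these restricted modules, with highest weights $\mu_j$.
A twist of $\End(V_j)$ is a $\bG^\sigma$-submodule of $\End(L)$, so
\begin{equation}\label{endv}
\text{the matrix coefficients of }\End(V_j)\text{ lie in }R_2.
\end{equation}
Let $b$ be the largest coefficient of a fundamental weight in $\mu_1,\dots,\mu_s$. Then $b<p$ and $b<d$.

Let $v$ be a highest weight vector of $L$, let $f$ be the corresponding coordinate in a basis of weight vectors, and put $\varphi=f\circ c$.
Suppose that $\bC\bU$ is the Levi decomposition of a $\sigma$-stable standard parabolic subgroup fixing the line $\Bbbk v$,
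and let $\bU^-$ be opposite to $\bU$. If $g=u^-lu\in\bG^\sigma\cap\bU^-\bC\bU$, then the three factors are unique and so lie in $\bG^\sigma$.
As $f$ is fixed by $\bU^-$ and is an eigenvector for $\bC$, we get
\begin{equation}\label{gauss}
\varphi(g)=\varphi(u^-)+\varphi(l)+f(gv)\varphi(u).
\end{equation}
We will write the right side as a rational function of $g$, clear denominators, and apply Lemma~\ref{local}.
We use root coordinates $u=\prod_\beta x_\beta(t_\beta)$ on $\bU$ and on $\bU^-$.
Different twists of $t_\beta$ will have different denominators, so we first bound their number.

\step{Step 2. Only few twists occur.}
Suppose that the restriction of $\varphi$ to $\bU^\sigma$ is a linear combination of monomials in the twists $t_\beta^{p^i}$,
where each monomial has degree at most $2^D$ and involves at most $D$ values of $i$, and $D\ge m$.
We claim that after discarding some monomials only $O(D^4)$ different twists remain. The same proof works for $\bU^-$.

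For some $a\le3$, the map $\sigma^a$ is the standard Frobenius map for a field of order $q=p^e$.
So we read $i$ modulo $e$, and may assume that $e$ is much larger than $D^2$.
Let $\eta$ be the cocharacter equal to the sum of the positive coroots.
For $z\in\F_q^\times$, the element $\prod_{j<a}\sigma^j(\eta(z))$ lies in $\bT^\sigma$.
Conjugation by it multiplies a nonconstant monomial by $z^w$, where $w=\sum_{i\bmod e}n_ip^i$ and $n_i\ge0$.
Here $n_i>0$ for each $i$ involved in the monomial, only $O(D)$ of the $n_i$ are nonzero, and $\sum n_i\le2^{B}$ for a fixed $B=O(D)$.
As $c$ vanishes on $\bT^\sigma$, the function $\varphi$ is an eigenfunction for conjugation by $\bT^\sigma$.
Discarding the monomials with other characters, we make $w$ modulo $q-1$ the same for all monomials.

Arrange the positions $i$ on a circle, and split those with $n_i>0$ into clusters by cutting at gaps longer than $B+1$.
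The carries from a cluster end within $B$ positions after it. Hence the base $p$ expansion of $w$ modulo $q-1$
has $O(D^2)$ nonzero digits, and each $i$ with $n_i>0$ is within distance $O(D^2)$ of one of them.
This expansion does not depend on the monomial, and the claim follows.

\step{Step 3. The case $b\le30m$.}
Let $I$ be the union of the supports of the $\mu_j$, a set of simple roots. It is invariant under the diagram symmetry induced by $\sigma$.
Let $\bC\bU$ be the parabolic subgroup whose Levi factor has the simple roots outside $I$.
The \emph{level} of an element of the root lattice is the sum of its coefficients at $I$.

The Weyl orbit of $\mu_j$ has at most $d$ elements. So a set of pairwise orthogonal roots contains at most $m$ roots not orthogonal to $\mu_j$.
In particular $\mu_j$ has support of size at most $2m$, so the levels of all roots and all numbers $\langle\mu_j,\beta^\vee\rangle$ are $\poly(m)$.
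The longest element $w_0$ is a product of reflections in pairwise orthogonal roots, hence $\mu_j-w_0\mu_j$ has level $\poly(m)$.
Grade $V_j$ by the level of $\mu_j-\nu$, where $\nu$ is the weight, and grade $L$ by the sum of the degrees in its tensor factors.
There are $\poly(m)$ degrees. Thus $\bU$ and $\bU^-$ each act trivially on the factors of a flag of length $\poly(m)$ in $L$,
and their matrix entries on $L$ are polynomials of degree $\poly(m)$ in at most $m$ twists of the root coordinates.
By Lemma~\ref{unip} and Step~2, $\varphi(u)$ and $\varphi(u^-)$ are polynomials of degree $\poly(m)$ in $\poly(m)$ twists of the root coordinates.

Next we consider $\varphi(l)$. Write $l=l_1\cdots l_k\tau$, where $\tau\in\bT^\sigma$ and the $l_i$ lie in the
direct factors $C_i$ of $[\bC,\bC]^\sigma$ given by the $\sigma$-orbits of simple components.
The function $\varphi$ is a homomorphism on each $C_i$, and $\varphi(l)=\sum\varphi(l_i)$.
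Only the nonperfect $C_i$ contribute, and they have bounded order.
Moreover, $\varphi(l_i)$ depends only on the automorphism which $l$ induces on the image of $C_i$ in $\GL(L)$.
Indeed, $O_p(C_i)=1$, so an element of $C_i$ which acts on this image as an element of $\bT^\sigma$ is a $p'$-element and is killed by $\varphi$.
By interpolation, $\varphi(l)$ is a polynomial of bounded degree in the entries of $l^{\pm1}$, where $l=(u^-)^{-1}gu^{-1}$.

It remains to express the root coordinates through $g$. Let $v_j$ be a highest weight vector of $V_j$, with coordinate $f_j$, and set
\[ \delta_0(g)=\prod_jf_j(gv_j)f_j(g^{-1}v_j). \]
By~\eqref{endv}, $\delta_0\in R_{2s}$, and $\delta_0(1)=1$. If $\delta_0(g)\ne0$, then the Bruhat decomposition shows that
$g\in\bU^-\bC\bU$, and $u^-v_j=gv_j/f_j(gv_j)$. So the coordinates of all $u^-v_j$ lie in $\delta_0^{-1}R_{2s}$.

Let $Z$ be the scheme-theoretic stabilizer of $(v_1,\dots,v_s)$ in $\bU^-$. It is the intersection of $\bU^-$ with a subgroup scheme
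whose reduced part is $\bC\bU$. By a theorem of Wenzel~\cite[Theorem~10]{wenzel}, valid for all $p$,
such an intersection is the product of its intersections with the root subgroups.
For each root $-\beta$ of $\bU^-$ there is a $j$ with $h=\langle\mu_j,\beta^\vee\rangle>0$, and $x_{-\beta}(t)v_j$ has a coordinate
which is a nonzero multiple of $t^h$. Hence $Z$ lies in the kernel of the Frobenius map $t\mapsto t^Q$ for a power $Q=\poly(m)$ of $p$, possibly $Q=1$.
Therefore $t_{-\beta}^Q$ is a regular function on $\bU^-/Z$. This quotient is the orbit of $(v_1,\dots,v_s)$, which is closed as $\bU^-$ is unipotent.
So $t_{-\beta}^Q$ is a polynomial in the coordinates of the $u^-v_j$. We may omit the constant coordinates $f_j(u^-v_j)=1$
and take the polynomial to be homogeneous for $\bT$. Each remaining coordinate has positive degree in our grading,
so the polynomial has degree at most $Q$ times the level of $\beta$.
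The same argument applies to $u$, using $f_j\circ u=(f_j\circ g)/f_j(gv_j)$.

Substitute all this into~\eqref{gauss}. A product $\delta$ of $\poly(m)$ twists of $\delta_0$ clears the denominators.
We include one more factor $\delta_0$, so that the resulting identity also holds where $\delta_0$ vanishes.
Then $\delta$ and $\delta\varphi$ lie in $R_{\poly(m)}$, and Lemma~\ref{local} finishes this case.

\step{Step 4. The case $b>30m$.}
Let $V=V_j$ have highest weight $\mu$ with coefficient $b$ at a simple root $\alpha$. Since $p>30$,
Premet's theorem~\cite{premet} says that $V$ has the same weights as the Weyl module. In particular, if $\nu$ is a weight
and $\langle\nu,\beta^\vee\rangle>0$, then $\nu-\beta$ is a weight.
There are $r$ linearly independent positive roots whose supports contain $\alpha$, and subtracting any at most $b/3$ of them from $\mu$ gives a weight.
As $V$ has at most $2^m$ weights, $r\le m$. It follows that $p$ exceeds the Coxeter number, and the Lie algebra $\mathfrak g$ is an irreducible module.

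Let $\theta$ be the highest root and $X_\theta$ its root vector. The weights $\mu-i\theta$, $0\le i\le b$,
give $b+1$ distinct eigenvalues of the coroot of $\theta$ on $V$. If $X_\theta^k=0$ on $V$, then the representation theory of
$\mathfrak{sl}_2$ allows at most $2k-1$ eigenvalues. Hence $X_\theta^k\ne0$ for $k\le b/2$.
Choose a weight vector $x$ and a weight coordinate $x^*$ with $x^*(X_\theta^kx)\ne0$.
For $X\in\mathfrak g$, the value $x^*(X^kx)$ is a fixed nonzero multiple of the $k$-th power of the $\theta$-coordinate of $X$.
So, for all $y\in\bG$ and $X\in\mathfrak g$, the $k$-th power of the function
\[ g\mapsto\text{the $\theta$-coordinate of }\Ad(yg)X \]
is a matrix coefficient of $\End(V)$. These functions span the matrix coefficients of $\mathfrak g$, a space of dimension $\poly(m)$.
Choosing a basis among them and using~\eqref{endv}, we conclude that
\begin{equation}\label{adjoint}
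\text{polynomials of degree }b\cdot\poly(m)\text{ in the entries of }\Ad(g)\text{ lie in }R_{\poly(m)}.
\end{equation}

Take the Borel subgroup as our parabolic, so that $\varphi(l)=0$. Here $\sigma$ is the Frobenius map of a structure over some field $\F_{q_0}$,
and there is an exponential isomorphism from the Lie algebra of $\bU$ to $\bU$, see~\cite[Section~5]{seitz}.
Choose a $\sigma$-fixed basis $y_1,y_2,\dots$ of this Lie algebra, homogeneous and ordered by height.
Every $u\in\bU^\sigma$ is $\prod\exp(s_iy_i)$, where the $s_i\in\F_{q_0}$ are polynomials of degree $\poly(m)$ in the root coordinates.
The entries of $\exp(sy_i)$ on $L$ are linear combinations of monomials of degree at most $b\cdot\poly(m)$
in the at most $m$ twists of $s$ which occur in the tensor decomposition of $L$.
Let $\mathcal M$ be the set of all monomials with this degree bound in these twists, viewed as functions on $\F_{q_0}$.

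Write a coordinate of $c(\exp(sy_i))$ as $\psi(s)=\sum_{w<q_0}a_ws^w$. By the cocycle identity,
$\psi(s+s')-\psi(s)$ lies in the span of $\mathcal M$ for each $s'\in\F_{q_0}$. So does its coefficient at $(s')^{p^k}$, for $p^k<q_0$, which is
$\sum_wa_w\binom{w}{p^k}s^{w-p^k}$. Taking $k$ to be the position of a nonzero base $p$ digit of $w$, we see that
each nonconstant monomial of $\psi$ is a twist of $s$ times an element of $\mathcal M$.
Expanding $c(u)$ along the product $\prod\exp(s_iy_i)$, we write $\varphi(u)$ as a combination of monomials of degree $b\cdot\poly(m)$
in twisted root coordinates, each involving at most $m+1$ twists. By Step~2, $\poly(m)$ twists suffice in total. The same holds for $\varphi(u^-)$.

Order a Chevalley basis by decreasing height, and let $\delta_0(g)$ be the product of the leading principal minors of $\Ad(g)$.
If $\delta_0(g)\ne0$, then $g\in\bU^-\bT\bU$, and the entries of $\Ad(u^-)$ and $\Ad(u)$ are ratios of minors with denominators dividing $\delta_0$.
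The root coordinates are polynomials in these entries, of degree at most the height of the root.
So a product $\delta$ of $\poly(m)$ twists of $\delta_0^{E}$, where $E=b\cdot\poly(m)$, clears the denominators in~\eqref{gauss}.
We take $E$ large enough for the identity to hold also where $\delta_0$ vanishes.
By~\eqref{adjoint}, both $\delta$ and $\delta\varphi$ lie in $R_{\poly(m)}$, and Lemma~\ref{local} applies.\qed

\section{Short orbits}\label{sorb}

We call a group \emph{$N$-tame} if it is a quotient of a transitive permutation group of degree at most $N$.
The permutation group need not be known to the algorithms.

\begin{lemma}\label{chief}
Let $X\le\GL_d(p)$ be irreducible, where $d,p\le N$. Then the group induced by $X$ on any of its abelian chief factors is $\qp(N)$-tame.
\end{lemma}
\begin{proof}
The natural module is induced from a primitive module of a subgroup $X_1$ of index at most $d$.
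Let $P$ be the image of $X_1$ on that module, and let $X_2$ be the preimage of $F^*(P)$.
By Proposition~\ref{cfsg}, $|X:X_2|=\qp(N)$. The core of $X_2$ is a subdirect product of normal subgroups of copies of $F^*(P)$.
Hence it is quasinilpotent, lies in $F^*(X)$, and centralizes all abelian chief factors of $X$.
\end{proof}

\begin{lemma}\label{cyclic}
In an $N$-tame group, every cyclic quotient of a subgroup of index $\qp(N)$ has order $\qp(N)$.
\end{lemma}
\begin{proof}
We may work in a transitive group $T$ of degree at most $N$, with a subgroup $T_1$ of index at most $N'=\qp(N)$.
Every composition factor of $T$ occurs in one of at most $\log N$ primitive groups, given by a maximal chain of block systems.
By Proposition~\ref{cfsg}, the orders of the nonalternating ones have only $(\log N)^{O(1)}$ prime divisors in total.
A composition factor of $T_1$ is a composition factor of a subgroup of index at most $N'$ in a composition factor of $T$.
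For such a subgroup of $\Alt(k)$, either $k=O(\log N')$, or it lies between the pointwise and the setwise stabilizer
of a set of size at most $\log N'$, by~\cite[Theorem~5.2A]{dm}. In both cases its abelian composition factors have order $O(\log N')$.
So a cyclic quotient of $T_1$ involves $(\log N)^{O(1)}$ primes, and each of its Sylow subgroups has order at most $N$.
\end{proof}

\begin{proposition}\label{short}
Let $H\le\GL(M)$ be irreducible and $N$-tame, where $M$ is a space over $\F_p$ and $\dim M,p\le N$.
In time $\qp(N)$ we can compute a nonempty set $\mathcal S(H,M)$ of $\qp(N)$ subgroups of index $\qp(N)$ in $H$,
each fixing a nonzero vector of $M$. This set is canonical, that is, it is respected by isomorphisms of pairs $(H,M)$.
\end{proposition}
\begin{proof}
We build a forest whose nodes are pairs $(K,Y)$, where $K\le H$ and $Y$ is an irreducible $K$-submodule of $M\otimes\Bbbk$, taken up to isomorphism.
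The roots are all pairs with $K=H$. Suppose that $d=\dim Y>1$.
Let $\overline K$ be the image of $K$ in $\mathrm{PGL}(Y)$, and let $A$ be the preimage of $\Soc(\overline K)$ in the image of $K$ in $\GL(Y)$.
We define a canonical nonempty set of $\qp(N)$ nonzero subspaces of $Y$, each of dimension at most $d/2$.

If $A$ does not act homogeneously, we take its homogeneous components. Otherwise, $A$ is a central product
of a group $A_1$ of class at most two and some quasisimple groups. By homogeneity, there are at most $\log d$ quasisimple factors
and the center of $A_1$ consists of scalars. Hence the abelian part of $\Soc(\overline K)$ has order at most $d^2$; this order is prime to $p$.
Consider all elements of prime order other than $p$ which lie in the abelian part or in one nonabelian simple factor of $\Soc(\overline K)$.
In an alternating factor of degree greater than $6$ we keep only those moving at most four points.
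Such elements exist, and by Proposition~\ref{cfsg} there are $\qp(N)$ of them. Their lifts are semisimple and not scalar.
We take all their eigenspaces of dimension at most $d/2$.

The children of $(K,Y)$ are the pairs $(K',Y')$, where $K'$ is the stabilizer of one of the chosen subspaces
and $Y'$ is an irreducible $K'$-submodule of it. The set of subspaces is $K$-invariant, so $|K:K'|=\qp(N)$.
The forest has depth at most $\log N$. Thus it has $\qp(N)$ nodes, its subgroups have index $\qp(N)$,
and each node is defined over a field of degree $\qp(N)$ over $\F_p$. We can compute it by Proposition~\ref{beals} and module algorithms.

Let $\mathcal S(H,M)$ consist of the kernels of $K$ on $Y$ for all leaves $(K,Y)$. At a leaf $\dim Y=1$,
so these kernels have index $\qp(N)$ by Lemma~\ref{cyclic}. Each of them fixes a nonzero vector of $M\otimes\Bbbk$, and hence of $M$.
\end{proof}

\section{Transporting vectors}\label{strans}

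Consider a process which holds a finite group $\Gamma$, given by generators, and a list of \emph{registered} $\Gamma$-modules over prime fields.
At the start $\Gamma=1$ and the list is empty. A $\Gamma$-module over $\F_p$ is \emph{admissible} if each of its composition factors
occurs in a tensor product of at most four registered $\F_p$-modules and their duals. We allow four operations.
\begin{enumerate}
\item[(A)] Replace $\Gamma$ by $\Gamma\times\GL(X)$ and register $X$.
\item[(B)] Replace $\Gamma$ by a group mapping onto $\Gamma$. We are given generators of the kernel and an algorithm for lifting elements.
\item[(C)] Given an action of $\Gamma$ on a set $\Omega$ and a prime $p$, register $\F_p^\Omega$.
\item[(D)] Given vectors $y,y_0$ of an admissible module $Y$, find $\gamma\in\Gamma$ with $\gamma y=y_0$ if it exists, and replace $\Gamma$ by the stabilizer of $y$.
\end{enumerate}
Each operation may depend on the results of the earlier ones.

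\begin{theorem}\label{process}
Let $N$ bound the number of operations, the primes, dimensions and set sizes in them,
and the time needed to multiply, invert, lift and apply group elements.
Then the process can be carried out in Monte Carlo time $\qp(N)$, given the tensor isomorphism oracle for the primes involved.
\end{theorem}
\begin{proof}
We maintain one system of tensors for each prime. Let $K$ be the direct product of their automorphism groups.
We also maintain a subgroup $\Delta\le K\times\Gamma$ with the following properties.
\begin{enumerate}
\item[(i)] $\Delta$ projects onto $\Gamma$.
\item[(ii)] Every registered module is \emph{linked}: it is a space of one of the systems, and $k$ and $\gamma$ act on it in the same way for all $(k,\gamma)\in\Delta$.
\item[(iii)] We have a \emph{pullback procedure}, which does not use the oracle. Given a coset $L$ in $K\times\Lambda$, where $\Lambda$ is any product of matrix groups,
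it computes the coset $\{(k,\lambda,\gamma)\mid(k,\lambda)\in L,\ (k,\gamma)\in\Delta\}$.
\end{enumerate}
The factor $\Lambda$ carries the spaces adjoined later. Each change of $\Delta$ will append at most one stage to the pullback procedure.

Duals, sums, tensor products and $\Gamma$-subquotients of linked modules become linked once we adjoin them to the systems;
this does not change $\Delta$. Suppose that we want the elements of $\Gamma$ which map given vectors or subspaces of linked modules to given ones.
We add these objects to the systems, find the corresponding coset $L$ in $K$ by Proposition~\ref{systems}, and pull it back.
By~(i) and~(ii), its projection to $\Gamma$ is exactly the required coset. If we keep the added objects in the systems,
then $K$, $\Delta$ and $\Gamma$ are replaced by stabilizers, and (i)--(iii) hold with the same procedure.

For (A), adjoin the space $X$ with no tensors and let both $\GL(X)$-components of an element of $\Delta$ be equal. The new stage copies this component.
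For (B), replace $\Delta$ by its full preimage. The new stage lifts the generators and the representative, and adds the kernel.
For (C), adjoin $\F_p^\Omega$ with its coordinatewise multiplication, so that $K$ acquires a factor $\Sym(\Omega)$,
and require $k$ and $\gamma$ to agree on $\Omega$. The new stage finds the stabilizer of the diagonal of $\Omega\times\Omega$ by Proposition~\ref{string}.

Now consider (D). Suppose that $Y_0$ is a submodule containing $y_0-y$ and all $\gamma y-y$; at first $Y_0=Y$.
Let $Y_1$ be a maximal submodule of $Y_0$. Then $\Gamma$ acts on the affine space $E=(y+Y_0)/Y_1$, with irreducible linear part $M=Y_0/Y_1$.
Let $e,e_0\in E$ be the images of $y,y_0$. It suffices to find $\gamma$ with $\gamma e=e_0$ and to pass to the stabilizer $\Gamma_e$,
for then we can continue with $Y_1$ and $\gamma^{-1}y_0$. There are at most $N$ such rounds.

We begin a round by replacing the registered modules with their composition factors, which does not affect admissibility.
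Let $U\unlhd\Gamma$ be the kernel of the action on all of these. It is the stabilizer of bases of linked modules,
so we can compute it with the oracle. Replace $\Delta$ by $\Delta(1\times U)$; the new stage adds the generators of $U$.
The registered modules remain linked, although other spaces may not. Since $M$ is admissible, we can find it as a subquotient
of a tensor product of registered modules and their duals, and link it. In particular, $U$ acts trivially on $M$.
Let $H$ be the image of $\Gamma$ on $E$. We use the first of the following cases which applies.

\medskip\noindent\emph{Case 1: $U$ acts nontrivially on $E$.}
As $M$ is irreducible, $U$ induces all translations. We find $\gamma\in U$ with $\gamma e=e_0$ by linear algebra,
and we find $U_e$ as the kernel of $U\to M$. Replace $\Delta$ by $\Delta\cap(K\times\Gamma_e)$.
The new stage multiplies each generator and the representative by an element of $U$ so that it fixes $e$, and adds the generators of $U_e$.
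This is correct since $1\times U$ was a normal subgroup of $\Delta$. The same method gives generators of $\Gamma_e$.

\medskip\noindent\emph{Case 2: $H$ fixes a point $o\in E$.}
We have to map $e-o$ to $e_0-o$ in the linked module $M$, which we can do.

\medskip
Let $t=(\log N)^{O(1)}$ be the bound of Theorem~\ref{cocycle}, and put $Z=(M\oplus M^*\oplus\F_p)^{\otimes t}$.
Let $A$ be the linear span of the image of $H$ in $\End(Z)$.
Realize $E$ as an affine hyperplane in the $H$-module $\widehat E$, which is an extension of the submodule $M$ by a trivial module.

\medskip\noindent\emph{Case 3: the action of $\F_p[H]$ on $\widehat E$ factors through $A$.}
This can be checked by linear algebra. As $H$ has no fixed point, $M$ is nontrivial and each $x\in E$ generates $\widehat E$.
The subspaces $\Ann_A(x)\le\End(Z)$ satisfy $\Ann_A(hx)=h\Ann_A(x)h^{-1}$.
If $\Ann_A(x)=\Ann_A(x')$ for $x,x'\in E$, then $x\mapsto x'$ extends to an endomorphism $\psi$ of $\widehat E$, and $\psi-1$ maps $\widehat E$ into $M$.
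This map vanishes on $M$, since otherwise its kernel would give a fixed point. As $M$ is nontrivial, $\psi=1$ and $x=x'$.
So we link $\End(Z)$, which has dimension $\qp(N)$, and map the subspace $\Ann_A(e)$ to $\Ann_A(e_0)$.

\medskip\noindent\emph{Case 4: none of the above holds.}
We claim that the image of $\Gamma$ on $M$ is $\qp(N)$-tame.
If $H$ contains a nontrivial translation, then $M$ is a chief factor of $\Gamma/U$.
This group is a subdirect product of irreducible groups, so $M$ is isomorphic to a chief factor of one of them, and Lemma~\ref{chief} applies.

Otherwise $H$ is faithful on $M$, and the cocycle $c(h)=he-e$ is not a coboundary. We use a standard argument, cf.~\cite{ag}.
Let $B$ be a minimal normal subgroup of $H$. Since $M^B=0$, the group $H^1(H,M)\ne0$ embeds in $H^1(B,M)^H$.
If $C=C_H(B)$ were nontrivial, then $M$ would have no trivial $C$-composition factors, and neither would $H^1(B,M)$, a contradiction.
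Hence $C=1$ and $B$ is a power of a nonabelian simple group $S$.
If $S$ were of Lie type in characteristic $p$, then by Theorem~\ref{cocycle} the coordinates of $c$ would be matrix coefficients of $Z$,
and we would be in Case~3. By Proposition~\ref{cfsg}, $S$ is alternating of degree $O(N)$ or has order $\qp(N)$.
So some nontrivial element of $S$ has $\qp(N)$ conjugates in $H$, and $H$ acts on them faithfully. This proves the claim.

By Proposition~\ref{short} we find a nonzero orbit of length $\qp(N)$ in $M^*$; it spans $M^*$.
Let $\Omega$ be the set of affine functions $E\to\F_p$ with linear part in this orbit.
Evaluation gives an injective equivariant map $E\to\F_p^\Omega$. We link $\F_p^\Omega$ as in (C), without registering it,
and map the image of $e$ to that of $e_0$.

\medskip
Registered modules always have dimension at most $N$, so the bounds $\qp(N)$ do not compound from round to round.
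There are at most $N^2$ rounds, and each adds $\qp(N)$ data to the systems and a bounded number of stages to the pullback procedure.
The stages run one after another, and we reduce the generating sets after each. Hence the total time is $\qp(N)$.
\end{proof}

\section{Proof of Theorem~\ref{main}}\label{smain}

We first treat quotients of permutation groups. In this section \emph{small} means $\qp(n)$.
We describe a process as in Section~\ref{strans} with small $N$, so that Theorem~\ref{process} gives the running time.
To register a $\Gamma$-set is to apply (C) for all primes $p\le n$.

Build a characteristic series $G=N_0>N_1>\dots>N_s=1$ from the bottom. The \emph{layer} $N_i/N_{i+1}$ is the product
of all nonabelian minimal normal subgroups of $G/N_{i+1}$, if there are any. Otherwise it is the product of all minimal normal
$p$-subgroups, for the least prime $p$ for which they exist. An abelian layer is a completely reducible module.
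We do the same for $G_0$, and reject unless the corresponding layers are isomorphic.

For a nonabelian layer, let $\Sigma$ consist of the $3$-cycles in its alternating factors of degree greater than $6$,
and of all elements of its other simple factors. For an absolute constant $C$, the layer is presented by the generators $\Sigma$
and all relations of length at most $C$. Indeed, $\Alt(k)$ is presented by $x_i=(1\,2\,i)$ and $x_i^3=(x_ix_j)^2=1$, $i\ne j$,
and every $3$-cycle is a word of bounded length in the $x_i$.
The set of words of length at most $C$ in $\Sigma$ is small and invariant under all automorphisms of the layer.

We proceed by induction on $i$. At stage $i$, the group $Q=G/N_i$ is identified with the corresponding quotient of $G_0$,
and $\Gamma$ maps onto $\Aut(Q)$. Every abelian layer of $Q$ is registered, and so is the set of words of every nonabelian layer.

Suppose that an object $x$ is built from $G$, and $x_0$ is built from $G_0$ by the same isomorphism-invariant rule.
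To \emph{transport} $x$ is to find $\gamma\in\Gamma$ with $\gamma x=x_0$, to change our identifications by $\gamma$ so that $x_0$ becomes $x$,
and to replace $\Gamma$ by the stabilizer of $x$. No isomorphism from $G$ to $G_0$ is lost in this way, and we reject if $\gamma$ does not exist.

\subsection{Transporting sets of subgroups}

Besides vectors of admissible modules, we can transport two kinds of sets.
If each member of a small set has a small $\Gamma$-orbit, we list and register the union of these orbits and transport a characteristic vector.
If $\{y_1,\dots,y_k\}$ is a small set of vectors in a module $Y$, we multiply $\Gamma$ by $\Sym(k)$ using (B), register its natural action,
and transport $(y_1,\dots,y_k)\in Y\otimes\F_p^k$. This requires $Y\otimes\F_p^k$ to be admissible.

\begin{lemma}\label{cohom}
Let $X$ be an $\F_p[Q\rtimes\Gamma]$-module, and let $a\le2$. Every $\Gamma$-composition factor of $H^a(Q,X)$
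occurs in a tensor product of $X$ with at most $a$ registered modules or their duals.
\end{lemma}
\begin{proof}
Let $B$ be the lowest layer of $Q$. By the Lyndon--Hochschild--Serre spectral sequence, $H^a(Q,X)$ has a $\Gamma$-invariant filtration
by subquotients of the groups $H^j(Q/B,H^{a-j}(B,X))$. By induction it suffices to treat one layer $B$, with $a=1,2$.
If $B$ is a $p'$-group, the cohomology vanishes. If $B$ is an elementary abelian $p$-group, we filter $X$ by submodules with
trivial action of $B$ on the factors. Now $H^1(B,\F_p)=B^*$, and $H^2(B,\F_p)$ is filtered by $B^*$ and $(\Lambda^2B)^*$.
If $B$ is nonabelian, then $H^1(B,X)$ and $H^2(B,X)$ are naturally subquotients of the spaces of $X$-valued functions
on the generators and on the relators of its invariant presentation.
\end{proof}

\begin{proposition}\label{family}
We can transport any small set $\mathcal H$ of subgroups of small index in $Q$.
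\end{proposition}
\begin{proof}
Consider all chains $Q=H_0>H_1>\dots>H_k\in\mathcal H$ in which each subgroup is maximal in the previous one.
They have polylogarithmic length, and $H_j$ is generated by $H_{j+1}$ and one of its cosets. So their number is small and we can list them.
We transport the set of pairs $(H_j,H_{j+1})$ for $j=0,1,\dots$ in turn. At the end the members of $\mathcal H$ have small orbits,
and we transport $\mathcal H$ itself.

Fix $j$. We may assume that the set of the $H_j$ is $\Gamma$-invariant. For a pair $(H_j,H_{j+1})$, let $D$ be the core of $H_{j+1}$ in $H_j$,
so that $P=H_j/D$ is primitive of small degree. Let $R=D$ if $\Soc(P)$ is abelian, and let $R/D=\Soc(P)$ otherwise.
By Proposition~\ref{cfsg}, $R$ has small index in $Q$. List all subnormal series $H_j=R_0\rhd R_1\rhd\dots\rhd R_l=R$ with simple factors,
for all pairs; again their number is small. We transport the set of pairs $(R_t,R_{t+1})$ for $t=0,1,\dots$ in turn.

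Suppose that all $R_t$ lie in a small $\Gamma$-invariant set $\mathcal R$ of subgroups of small index.
A subgroup of $Q$ has at most $\log|Q|$ normal subgroups with nonabelian simple quotient.
So the pairs with nonabelian $R_t/R_{t+1}$ have small orbits, and we can transport the set of them.
A pair with quotient of prime order $p$ is described by the homomorphisms $R_t\to\F_p$ with kernel $R_{t+1}$.
These are nonzero vectors in one summand of
\[ Y=\bigoplus_{T\in\mathcal R}\Hom(T,\F_p)\simeq H^1(Q,\F_p^\Omega),\qquad\Omega=\bigsqcup_{T\in\mathcal R}Q/T, \]
where the isomorphism is given by Shapiro's lemma. After registering $\Omega$, Lemma~\ref{cohom} allows us to transport the set of all these vectors.

When this is done for all $t$, each pair $(H_j,R)$ has a small orbit. The subgroup $D$ is either $R$ or the intersection of polylogarithmically many
normal subgroups of $R$ with nonabelian simple quotients. So $(H_j,D)$ has a small orbit too.
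Its stabilizer acts on the images of $H_{j+1}$ through $\Aut(P)$, hence with an orbit of length at most $|H_j:H_{j+1}|\cdot|\Out(P)|$,
which is small by Proposition~\ref{cfsg}. Thus the pairs $(H_j,H_{j+1})$ have small orbits, and we transport the set of them.
\end{proof}

\subsection{Lifting through a layer}

Let $B=N_i/N_{i+1}$ and $\widetilde Q=G/N_{i+1}$. Identify $B$ with the corresponding layer of $G_0$ by an arbitrary isomorphism.
For nonabelian $B$ we can find such an isomorphism, and generators of $\Aut(B)$, since each simple factor is alternating or has small order.

\step{Step 1. Matching the actions.}
We attach to the layer a $Q$-module $X$ over some $\F_p$ and a small set $\mathcal H$ of subgroups of small index in $Q$.

If $B$ is abelian, let $X=B$. An irreducible summand $M$ of $X$ is a chief factor of the given permutation group,
hence of one of its transitive constituents. So the image of $Q$ on $M$ is $n$-tame.
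Let $\mathcal H$ consist of the preimages in $Q$ of the subgroups provided by Proposition~\ref{short}, for all such $M$ up to isomorphism.

If $B$ is nonabelian, fix a model for each isomorphism type of its simple factors. Let $\Theta$ be the set of isomorphisms
from the models onto the factors, modulo inner automorphisms. This is a small set on which $\Out(B)$ acts faithfully,
and $Q$ acts on it through $\Out(B)$. Let $X=\F_2^\Theta$, and let $\mathcal H$ be the set of point stabilizers in $Q$.

In both cases, we transport $\mathcal H$ by Proposition~\ref{family} and register $\Omega=\bigsqcup_{H\in\mathcal H}Q/H$.
Let $A$ be the image of $\F_p[Q]$ in $\End(\F_p^\Omega)$; it is a $\Gamma$-submodule.
The module $X$ is a direct sum of quotients of $\F_p^\Omega$, so the action of $Q$ on it is given by a vector $\rho\in\Hom(A,\End(X))$.
The same is true for the action coming from $G_0$.

Now multiply $\Gamma$ by $\Aut(B)$. For abelian $B$ this is operation (A). For nonabelian $B$ we use (B), and register $\Theta$ and the set of words of $B$.
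The module $\Hom(A,\End(X))$ is admissible, and we transport $\rho$.
After this, $G$ and $G_0$ induce the same homomorphism $Q\to\Out(B)$, and $\Gamma$ maps onto the group of pairs in $\Aut(Q)\times\Aut(B)$ compatible with it.

\step{Step 2. A nonabelian layer.}
Since $B$ has trivial center, $\widetilde Q$ is the fiber product of $Q$ and $\Aut(B)$ over $\Out(B)$, and the same holds for $G_0$.
So the two quotients are now identified, and the compatible pairs are exactly the automorphisms of $\widetilde Q$.
This completes the stage.

\step{Step 3. An abelian layer.}
The two extensions define classes $y,y_0\in H^2(Q,X)$, and this module is admissible by Lemma~\ref{cohom}.
We compute the submodule generated by $y$ and $y_0$. Fix a presentation of $Q$ of polynomial size, with $k$ relators.
Evaluating the relators on lifts of the generators in an extension gives a vector of $X^k$.
Changing the lifts changes it by an element of a computable subspace $X'$, and we obtain a linear embedding $H^2(Q,X)\to X^k/X'$.
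For $\gamma\in\Gamma$, the class $\gamma y$ is represented by the group $\widetilde Q$ itself, with the maps $X\to\widetilde Q\to Q$ changed by $\gamma$.
So its vector can be computed, and likewise for $\gamma y_0$. By repeatedly applying the generators of $\Gamma$
we find a basis of the submodule consisting of such classes, and we can apply any element of $\Gamma$ to this basis.
Now we transport $y$.

A compatible pair is induced by an isomorphism of the extensions if and only if it maps one class to the other.
In that case, solving a linear system gives lifts of the generators for which the values of the relators correspond,
and the isomorphism is obtained from~\cite[Theorem~3.1]{skr}.
This identifies $\widetilde Q$ with the quotient of $G_0$, and lifts every element of $\Gamma$ to an automorphism of $\widetilde Q$.
The automorphisms trivial on $Q$ and on $X$ form the group $Z^1(Q,X)$, which is found by linear algebra.
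Using (B), replace $\Gamma$ by the group of its elements together with their lifts. This group maps onto $\Aut(\widetilde Q)$, and the stage is complete.

\medskip
After $s\le\log|G|$ stages we have an isomorphism $G\to G_0$ and generators of $\Aut(G)$, unless we have rejected.
All sets and modules in this section have small size and dimension, with bounds independent of the stage, and all primes are at most $n$.
So Theorem~\ref{process} applies with small $N$.

Finally, let $G$ and $G_0$ be $p$-subgroups of $\GL_d(p)$. We use the lower exponent-$p$ central series.
This series, constructive membership and presentations can be computed in time polynomial in $d$ and $p$, see~\cite{luks}.
All layers are trivial $\F_p$-modules, so Step~1 consists of operation (A) alone, and Step~3 is unchanged. Theorem~\ref{main} is proved.\qed

\section{Proof of Theorem~\ref{hard}}\label{shard}

View a tensor as a linear map $W\to U\otimes V$, with image $\mathcal A$. Two tensors of the same format are isomorphic if and only if
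their images $\mathcal A,\mathcal A_0$ are \emph{equivalent} under $\GL(U)\times\GL(V)$.
The coset of isomorphisms is obtained from the coset of equivalences by linear algebra.

If $\dim U=\dim V$, add a zero coordinate to $V$. Put $s=\max(3,\dim U)$, and let $R\le U^s\otimes V^s$
consist of the block diagonal matrices $\mathrm{diag}(A,\dots,A)$, $A\in\mathcal A$.
Define a group $G$ on the set $U^s\times V^s\times(U^s\otimes V^s)/R$ by
\[ (u,v,z)(u',v',z')=(u+u',\,v+v',\,z+z'+u\otimes v'). \]
It has class two and the stated exponent, and $G/[G,G]=U^s\oplus V^s$. Define $R_0$ and $G_0$ from $\mathcal A_0$ in the same way.

The annihilator $R^\perp$ consists of the block matrices $(f_{ij})$ with $f_{ij}\in U^*\otimes V^*$ and $\sum_if_{ii}\in\mathcal A^\perp$.
It is spanned by the following elements of rank one, where $a$ and $b$ run through bases of $U^*$ and $V^*$:
\begin{enumerate}
\item $a\otimes b$ placed in one off-diagonal block;
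\item the product of the vector having $a$ in positions $i\ne j$ and the vector having $b$ in position $i$ and $-b$ in position $j$;
\item $(a_1,\dots,a_s)\otimes(b_1,\dots,b_s)$, where $\sum_{i=1}^sa_i\otimes b_i$ runs through a basis of $\mathcal A^\perp$, with one such decomposition for each basis element.
\end{enumerate}
Each element $x\otimes y$ of this list gives a homomorphism $(u,v,z)\mapsto(x(u),y(v),(x\otimes y)(z))$ from $G$
to the group of unitriangular $3\times3$ matrices over $\F_p$, which acts faithfully on $p^2$ points.
These homomorphisms have trivial common kernel, so we obtain a faithful permutation representation of polynomial degree.

Nonzero elements of $R$ have rank at least three. Hence $(u,v,z)$ and $(u',v',z')$ commute if and only if $u\otimes v'=u'\otimes v$.
If $u$ and $v$ are both nonzero, this forces $(u',v')$ to be a multiple of $(u,v)$.
For $u\ne0=v$ the solutions form $U^s$, and for $u=0\ne v$ they form $V^s$.
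As these spaces have distinct dimensions, both at least three, an isomorphism $G\to G_0$ preserves each of them.
Comparing commutators, we see that it induces an equivalence from $R$ to $R_0$. Conversely, every equivalence induces an isomorphism of the groups.

An equivalence from $R$ to $R_0$ gives a linear bijection $\omega:\mathcal A\to\mathcal A_0$.
Fix a basis $(A_j)$ of $\mathcal A$, and regard the tuples of linear maps $(A_j)$ and $(\omega A_j)$ from $U^*$ to $V$
as modules over the path algebra of a quiver with two vertices.
Their $s$-th direct powers are isomorphic. By the Krull--Schmidt theorem the modules themselves are isomorphic,
and we may also cancel the zero coordinate if one was added. So $\omega$ is induced by an equivalence from $\mathcal A$ to $\mathcal A_0$.
Clearly every equivalence from $\mathcal A$ to $\mathcal A_0$ gives one from $R$ to $R_0$ with the same $\omega$.
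This proves that the groups are isomorphic if and only if the tensors are.

It also shows that the coset of isomorphisms of the groups gives the coset of all possible maps $\omega$.
We lift its representative and generators by finding module isomorphisms, which takes polynomial time~\cite{ct}.
The equivalences fixing $\mathcal A$ pointwise form the unit group of the endomorphism ring of the module $(A_j)$.
By Skresanov's theorem~\cite[Theorem~1.6]{skr}, generators of the unit group of a finite ring of order $p^k$
can be found in time polynomial in $k$ and $p$. Adding them gives the full coset.\qed

\end{document}
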